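\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mJ}{\mathcal{J}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}

\title[Bogomolov--Miyaoka--Yau inequality for the top Chern class]
{The Bogomolov--Miyaoka--Yau inequality for the top Chern class of singular and open varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

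\begin{document}

\begin{abstract}
We prove the inequality
\[
\vol(\det\mE)\le (n+1)^{n-1}c_n(\mE)
\]
for rank $n$ subsheaves $\mE$ of the logarithmic cotangent bundle of an $n$-fold that contain enough one-forms from a semi-abelian variety. It bounds the canonical volume by the Euler characteristic for projective varieties with quotient singularities that are finite over an abelian variety, and for smooth open varieties that are finite over a semi-abelian variety. It also bounds from below the maximum likelihood degree of every subvariety of a torus, whatever its singularities. The constant is optimal in each dimension. The proof uses the obstruction to lifting Frobenius modulo $p^2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{History and Main results}
By the work of Miyaoka \cite{Miy77} and Yau \cite{Yau77}, a minimal surface $X$ of general type satisfies
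\begin{equation}\label{eq-BMY}
K_X^2\le 3c_2(X).
\end{equation}
Many applications use one of its extensions: to open surfaces \cite{Sak80}, to surfaces with quotient singularities, or to rank two subsheaves of the logarithmic cotangent bundle \cite{Miy84}.

The right-hand side of \eqref{eq-BMY} can be read in two ways. If it is read as a second Chern class, the analogue in dimension $n$ is Yau's inequality
\[
\big(2(n+1)c_2(X)-nc_1(X)^2\big)\cdot K_X^{n-2}\ge0 .
\]
This was extended to singular minimal models and pairs in \cite{GKPT19,GT22}, and to klt varieties with big canonical divisor by Iwai, Jinnouchi and Zhang \cite{IJZ25}. These inequalities involve only Chern classes of degree at most two.

If it is read as the Euler characteristic $e(X)$, then \eqref{eq-BMY} says that the topology bounds the canonical volume. A compact $n$-dimensional ball quotient has $K_X^n=(n+1)^{n-1}(-1)^ne(X)$, so the expected constant is $(n+1)^{n-1}$. Some hypothesis is needed when $n\ge3$, since $(-1)^ne(X)$ can be negative. Its non-negativity is known for smooth varieties that are finite over a semi-abelian variety \cite{FK00}. Its strict positivity is known for immersed submanifolds of complex tori with $K_X^n>0$, and is conjectured under a curvature assumption; see \cite[Section 4]{LZ22}.

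We prove the inequality with the expected constant, for singular and for open varieties.

\begin{thm}\label{thm-main}
\leavevmode
\begin{enumerate}[label=$(\arabic*)$]
\item Let $X$ be an $n$-dimensional normal complex projective variety with quotient singularities that admits a finite morphism to an abelian variety. Then
\[
K_X^n\le (n+1)^{n-1}(-1)^n\,\widehat c_n(X).
\]
\item Let $U$ be an $n$-dimensional smooth complex variety that admits a finite morphism to a semi-abelian variety. Write $U=X\setminus D$, where $X$ is smooth projective and $D$ is a simple normal crossing divisor. Then
\[
\vol(K_X+D)\le (n+1)^{n-1}(-1)^n\,e(U).
\]
\end{enumerate}
\end{thm}

Here $\widehat c_n(X)$ is the top orbifold Chern number, which equals the orbifold Euler characteristic. When $K_X+D$ is big, its volume is the non-pluripolar product $\langle c_1(K_X+D)^n\rangle$. Part (2) applies to every smooth very affine variety. For the complement of an essential hyperplane arrangement in $\PP^n$, it bounds the log canonical volume by $(n+1)^{n-1}$ times the beta invariant. In both parts the constant cannot be lowered, and ``finite'' cannot be weakened to ``generically finite'' (Subsection \ref{subsec-examples}).

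Next, we allow arbitrary singularities. Let $Z$ be an $n$-dimensional closed subvariety of a semi-abelian variety $G$. Denote by $\operatorname{crit}(Z)$ the number of zeros on $Z_{\rm reg}$ of a general invariant one-form of $G$. This is the maximum likelihood degree when $G$ is a torus \cite{Huh13}, and the degree of the conormal Gauss map when $G$ is abelian. Translating tangent spaces to the origin gives a map $Z_{\rm reg}\to\operatorname{Gr}(n,\operatorname{Lie}G)$. Denote by $\operatorname{pl}(Z)$ the number of points of $Z_{\rm reg}$ sent into the intersection of $n$ general Pl\"ucker hyperplanes.

\begin{thm}\label{thm-singular}
Every $n$-dimensional closed subvariety $Z$ of a complex semi-abelian variety satisfies
\[
\operatorname{pl}(Z)\le (n+1)^{n-1}\operatorname{crit}(Z).
\]
\end{thm}

Two natural questions are not settled here. For $n\ge3$ we do not prove that equality with positive volume forces a ball quotient. We also do not treat manifolds whose cotangent bundle is merely nef, since the proof needs one-forms.

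\subsection{Strategy of the proof}
Both theorems follow from one statement about subsheaves, in the manner of \cite{Miy84}. The word \emph{admissible} is explained in Definition \ref{defn-admissible}.

\begin{thm}\label{thm-subsheaf}
Let $X$ be a smooth complex projective $n$-fold, let $D$ be a simple normal crossing divisor, and let $\mE\subset\Omega^1_X(\log D)$ be an admissible locally free subsheaf of rank $n$. Then
\[
\vol(\det\mE)\le (n+1)^{n-1}c_n(\mE).
\]
\end{thm}

Put $L=\det\mE$, and let $\omega$ be a section of $\mE$ with finitely many zeros. For this outline, assume that they are simple. We first show that an effective $\mathbb{Q}$-divisor $\Delta$ with $L-\Delta$ ample is klt at one of the zeros at least. This adds multiplier ideals to the Koszul complex argument by which Zhang \cite{Zha97}, Hacon--Kov\'acs \cite{HK05} and Popa--Schnell \cite{PS14} showed that one-forms on varieties of general type have zeros. On its own, this step gives only Bogomolov's constant $4$ for surfaces.

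To reach the optimal constant, we reduce modulo a large prime $p$. The obstruction of Deligne and Illusie \cite{DI87} to lifting Frobenius defines an extension
\[
0\to\mO_X\to V\to F^*\mE\to0 .
\]
It is the inverse Cartier transform \cite{OV07} of the Higgs bundle $\mE\oplus\mO_X$. The use of this transform for Chern class inequalities is due to Langer \cite{Lan15}, who treated $c_2$. The form $\omega$ gives a section of $V\boxtimes\mO(1)$ on $X\times\PP^1$, and its zeros obey the residue theorem of Griffiths and Harris \cite{GH78}. Passing to a product with projective space in this way follows Ein and Lazarsfeld \cite{EL19}.

If the inequality fails, a dimension count gives a divisor on $X\times\PP^1$ that is very singular at all these zeros. We differentiate its equation, as in \cite{EKL95}, along a connection that preserves the zero scheme. The main new point is Proposition \ref{prop-invariance}: the $p$-curvature forces the derivatives to generate a module that is stable under differentiation along $\PP^1$, away from finitely many points of $X$. Together with the first step, this produces a section with exactly one non-zero residue, which is impossible.

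Section \ref{sec-pre} collects known results and reduces the problem to tori. Section \ref{sec-multiplier} treats multiplier ideals. Theorem \ref{thm-subsheaf} is proved in Section \ref{sec-frobenius}. Section \ref{sec-BMY} deduces Theorems \ref{thm-main} and \ref{thm-singular} and gives examples.

\section{Preliminary results}\label{sec-pre}

\subsection{Notation and conventions}
Varieties are irreducible and $n\ge1$. An \emph{snc pair} $(X,D)$ consists of a smooth projective variety and a reduced simple normal crossing divisor, possibly zero. We pass freely between Cartier divisors and line bundles. Subsheaves need not be saturated. For volumes and multiplier ideals $\mJ(\Delta)$ we refer to \cite{Laz04}.

In characteristic $p$, the letter $F$ denotes the absolute Frobenius, and $q$ denotes a power of $p$. For an ideal $\mathfrak a$, the ideal $\mathfrak a^{[q]}$ is generated by the $q$-th powers of its elements. On a smooth variety, $\mathfrak a^{[1/q]}$ is the smallest ideal $\mathfrak c$ with $\mathfrak a\subset\mathfrak c^{[q]}$.

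\subsection{Vanishing, test ideals and residues}
We use three known results.

\begin{thm}[{\cite{EV92}, \cite[Theorem 2.1.1]{AMPW}}]\label{thm-AN}
Let $(X,D)$ be a complex snc pair of dimension $n$, and let $A$ be an ample $\mathbb Q$-divisor whose fractional part is supported on $D$. Then
\[
H^i\big(X,\Omega^j_X(\log D)\otimes\mO_X(-\lceil A\rceil)\big)=0\quad\text{for } i+j<n .
\]
\end{thm}

This is the Serre dual of the statement in \cite{AMPW}, with $G=D$ in their notation.

For a non-zero function $a$ on a smooth variety over a perfect field of characteristic $p$, the test ideal $\tau(a^c)$ equals $(a^{\lceil cq\rceil})^{[1/q]}$ for all large $q$ \cite{BMS08}. Hence, for any ideal $I$,
\begin{equation}\label{eq-test}
\tau(a^c)\not\subset I\iff a^{\lceil cq\rceil}\notin I^{[q]}\ \text{ for all large }q.
\end{equation}

\begin{thm}[{\cite[Theorem 6.8]{HY03}}]\label{thm-HY}
Let $a$ be a non-zero function on a smooth affine variety in characteristic zero, and let $c>0$ be rational. For a model over a finitely generated domain $R\supset\mathbb Z$, the reduction of $\mJ(c\operatorname{div}a)$ equals $\tau(a^c)$ at all closed points of a dense open subset of $\Spec R$.
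\end{thm}

Let $Y$ be a smooth variety of dimension $r$ over an algebraically closed field. For a system of parameters $f_1,\dots,f_r$ at a point $y$ and a local $r$-form $t$, we write $\Res_y[t/f_1,\dots,f_r]$ for the Grothendieck residue. In local coordinates it has the following properties \cite[III.9]{Har66}, \cite{Lip84}.
\begin{enumerate}[label=(R\arabic*)]
\item The residue of $ht$ vanishes for every $h\in\mO_{Y,y}$ if and only if $t\in(f_1,\dots,f_r)\,\omega_Y$.
\item On $Y\times\mathbb A^1$, with coordinate $\mu$ on $\mathbb A^1$,
\[
\Res_{(y,0)}\Big[\sum\nolimits_i\mu^it_i\wedge d\mu\,\Big/\,f_1,\dots,f_r,\mu^q\Big]=\Res_y[t_{q-1}/f_1,\dots,f_r].
\]
\end{enumerate}

\begin{thm}[{Residue theorem, cf.~\cite{GH78,Lip84}}]\label{thm-residue}
Assume that $Y$ is projective. Let $\sigma$ be a section with finite zero scheme of a vector bundle $\mathcal W$ of rank $r$. Then, for every $t\in H^0(Y,\omega_Y\otimes\det\mathcal W)$,
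\[
\sum_{\sigma(y)=0}\Res_y[t/\sigma_1,\dots,\sigma_r]=0,
\]
where each term is computed in a local frame of $\mathcal W$.
\end{thm}

This holds in every characteristic. Up to sign, the sum is the map to $H^r(Y,\omega_Y)$ given by the Koszul resolution of the zero scheme, and that map kills restrictions of global sections.

\subsection{Admissible subsheaves}
Let $(X,D)$ be a complex snc pair of dimension $n$, and let $g\colon X\setminus D\to G$ be a morphism to a semi-abelian variety. The pullbacks of the invariant one-forms make up a subspace $\Lambda_g\subset H^0(X,\Omega^1_X(\log D))$. Their residues along the components of $D$ are constants.

\begin{defn}\label{defn-admissible}
A locally free subsheaf $\mE\subset\Omega^1_X(\log D)$ of rank $n$ is \emph{$g$-admissible} if $\Lambda_g\subset H^0(X,\mE)$ and there is a dense open set $U\subset X\setminus D$, with $g|_U$ quasi-finite, such that each $x\in X\setminus U$ satisfies one of the following:
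\begin{enumerate}[label=(\alph*)]
\item $\Lambda_g$ generates $\mE$ at $x$;
\item $x$ lies on a component of $D$ along which some element of $\Lambda_g$ has non-zero residue.
\end{enumerate}
It is \emph{admissible} if it is $g$-admissible for some $g$.
\end{defn}

The next lemma uses the multiplication maps of an abelian variety, as in Pardini's proof of the Severi inequality \cite{Par05}.

\begin{lem}\label{lem-torus}
It suffices to prove Theorem \ref{thm-subsheaf} when $G$ is a torus.
\end{lem}

\begin{proof}
Write $0\to\Gm^r\to G\to B\to0$, where $B$ is an abelian variety of dimension $b>0$. As $X$ is smooth, $g$ induces a morphism $f\colon X\to B$. Fix a line bundle $\Theta$ on $B$ all of whose twists by $\operatorname{Pic}^0(B)$ are very ample. For $l\ge1$, base change by multiplication by $l$ on $B$ gives an \'etale cover $\pi\colon X_l\to X$ of degree $l^{2b}$, a morphism $f_l\colon X_l\to B$, and a semi-abelian variety $G_l$ isogenous to $G$. The torsor $G_l\to B$ is defined by some $P_1,\dots,P_r\in\operatorname{Pic}^0(B)$. Put $P_0=\mO_B$.

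For $0\le i\le r$ choose a general basis $(\theta_{ij})_{j\ge0}$ of $H^0(B,\Theta\otimes P_i)$. The total number $\nu$ of these sections does not depend on $l$. Let $B^\circ$ be the complement of their divisors. The ratios $\theta_{ij}/\theta_{i0}$ embed $B^\circ$ as a closed subvariety of a torus, and $\theta_{i0}/\theta_{00}$ trivializes $P_i$ on $B^\circ$. So $G_l|_{B^\circ}\cong B^\circ\times\Gm^r$ is a closed subvariety of a torus $T$. Let $H$ be the sum of the divisors $H_{ij}=f_l^*\operatorname{div}\theta_{ij}$. By Bertini's theorem, $D'=\pi^*D+H$ has simple normal crossings. We obtain a morphism $g'\colon X_l\setminus D'\to T$.

Take local equations $h_{ij}$ of the $H_{ij}$ through a given point, pulled back from $B$. The forms $dh_{ij}$ lie in $\pi^*\mE$. They are part of a frame of $\Omega^1_{X_l}(\log\pi^*D)$, hence of $\pi^*\mE$. Replacing them by $dh_{ij}/h_{ij}$ defines a locally free sheaf $\mE'\subset\Omega^1_{X_l}(\log D')$ with
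\[
0\to\pi^*\mE\to\mE'\to\bigoplus\mO_{H_{ij}}\to0 .
\]
It contains $\Lambda_{g'}$. Away from $H$, the spaces $\Lambda_{g'}$ and $\pi^*\Lambda_g$ generate the same subsheaf, so conditions (a) and (b) are inherited there. Points of $H$ satisfy (b). Thus $\mE'$ is $g'$-admissible on each connected component of $X_l$, with open set $\pi^{-1}(U)\setminus H$.

We have $\vol(\det\mE')\ge l^{2b}\vol(\det\mE)$, summing over components. Since $H_{ij}\equiv l^{-2}\pi^*f^*\Theta$, we also have
\[
c_n(\mE')=l^{2b}\int_X c(\mE)\,(1-l^{-2}f^*\Theta)^{-\nu}=l^{2b}\big(c_n(\mE)+O(l^{-2})\big).
\]
Apply the torus case to $\mE'$ and let $l\to\infty$.
\end{proof}

Suppose now that $g=(g_1,\dots,g_\kappa)$ maps to $\Gm^\kappa$. For $u\in\mathbb A^\kappa$, put
\[
\omega_u=\sum_j u_j\,d\log g_j .
\]
As $g|_U$ is quasi-finite, generic smoothness gives a finite partition $U=\bigsqcup U_\beta$ into smooth locally closed subvarieties on which $g$ is unramified.

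\begin{lem}\label{lem-finite}
For general $u$, the zero scheme of $\omega_u\in H^0(X,\mE)$ is finite and contained in $U$.
\end{lem}

\begin{proof}
The forms $d\log g_j$ generate $\Omega^1_{U_\beta}$, so the pullback of a general $\omega_u$ to $U_\beta$ has finitely many zeros. The points of $X\setminus U$ satisfying (a) form a set of dimension less than $n$ on which $\Lambda_g$ generates a bundle of rank $n$, so a general $\omega_u$ has no zero there. At points satisfying (b), it has a non-zero residue.
\end{proof}

\section{Multiplier ideals at the zeros of a one-form}\label{sec-multiplier}

\subsection{Characteristic zero}

\begin{prop}\label{prop-multiplier}
Let $(X,D)$ be a complex snc pair of dimension $n$. Let $\mE\subset\Omega_X^1(\log D)$ be locally free of rank $n$, and put $L=\det\mE$. Let $\omega\in H^0(X,\mE)$ have finite, possibly empty, zero scheme $Z$, with ideal $I$. If $\Delta$ is an effective $\mathbb Q$-divisor and $L-\Delta$ is ample, then
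\[
\mJ(\Delta)\not\subset I .
\]
\end{prop}

\begin{proof}
Let $\mu\colon X'\to X$ be a log resolution of $(X,D+\Delta)$ obtained by blow-ups. Let $D'$ be the reduced divisor formed by the exceptional locus and the preimages of $D$ and $\Delta$. Put $\Gamma=\lfloor\mu^*\Delta\rfloor$. For a suitable small effective exceptional $\mathbb Q$-divisor $E$, the divisor $\mu^*(L-\Delta)-E$ is ample and has round-up $\mu^*L-\Gamma$.

Consider the two complexes in degrees $0\le j\le n$, with differential $\omega\wedge$ and terms
\[
\mK^j=\textstyle\bigwedge^j\mE\otimes L^{-1},\qquad
\mK'^j=\Omega^j_{X'}(\log D')\otimes\mO_{X'}(\Gamma-\mu^*L).
\]
The first is a Koszul complex, so $\mK\simeq\mO_Z[-n]$. By Theorem \ref{thm-AN}, $H^i(X',\mK'^j)=0$ for $i+j<n$. Hence the stupid truncation $\mK'^{\le n-1}$ has no hypercohomology in degree $n-1$, and the map
\[
H^0(X',\mK'^n)\to\mathbb H^n(X',\mK')
\]
is injective.

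There are natural maps $\mu^*\mK\to\mu^*\mK\otimes\mO_{X'}(\Gamma)\to\mK'$. They send $1\in H^0(X,\mK^n)$ to a non-zero section of $\mK'^n$. It follows that $1$ has non-zero image in
\[
\mathbb H^n\big(X',\mu^*\mK\otimes\mO_{X'}(\Gamma)\big)=\mathbb H^0\big(X,\mO_Z\otimes^{\mathbf L}R\mu_*\mO_{X'}(\Gamma)\big).
\]
By local vanishing \cite[Theorem 9.4.1]{Laz04}, $R\mu_*\mO_{X'}(K_{X'/X}-\Gamma)=\mJ(\Delta)$. Grothendieck duality then gives
\[
R\mu_*\mO_{X'}(\Gamma)=R\mathcal Hom(\mJ(\Delta),\mO_X),
\]
and the map from $\mO_X$ to this complex is dual to the inclusion $\mJ(\Delta)\subset\mO_X$. So the group above is $\operatorname{Hom}(\mJ(\Delta),\mO_Z)$, and the image of $1$ is the composite $\mJ(\Delta)\subset\mO_X\to\mO_Z$. Its non-vanishing is the assertion.
\end{proof}

\subsection{Large characteristic}
We need this conclusion modulo $p$, also for divisors that do not lift to characteristic zero.

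\begin{prop}\label{prop-uniform}
Let $R$ be a finitely generated $\mathbb Z$-algebra. Consider a family over $R$ of snc pairs $(X,D)$ of dimension $n$, together with
\begin{itemize}
\item a rank $n$ bundle $\mE$ with determinant $L$, and a fibrewise injective map $\mE\to\Omega^1_{X/R}(\log D)$;
\item sections $\omega_u$ of $\mE$, parametrized by an $R$-scheme $\mathcal U$ of finite type, with finite zero schemes defined by ideals $I_u$;
\item an integer $m>0$ and a divisor $N'$ such that $mL-N'$ is relatively ample, and $H^0(X,N')$ is free and compatible with base change.
\end{itemize}
Then there is $p_0$ with the following property. Let $p\ge p_0$ and $k=\overline{\mathbb F}_p$. For every $u\in\mathcal U(k)$ and every non-zero section $a$ of $N'$ on the corresponding fibre, there is a zero $x$ of $\omega_u$ such that
\[
a^{\lceil q/m\rceil}\notin I_{u,x}^{[q]}\quad\text{for all large }q .
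\]
\end{prop}

\begin{proof}
The pairs $(u,\operatorname{div}a)$ are parametrized by a scheme $\mathcal B$ of finite type over $\mathbb Z$. By \eqref{eq-test}, we must show that $\tau(a^{1/m})\not\subset I_u$ at all closed points of $\mathcal B$ of large residue characteristic. This condition is unaffected by extension of the finite residue field.

We use Noetherian induction on closed subsets of $\mathcal B$. Let $\mathcal B'$ be an integral closed subscheme. If it does not dominate $\Spec\mathbb Z$, it involves only one prime, which we discard. Otherwise, embed its function field in $\mathbb C$ and apply Proposition \ref{prop-multiplier} to $\Delta=\frac1m\operatorname{div}a$ on the generic fibre. There, the colength of $\mJ(\Delta)+I_u$ is smaller than that of $I_u$. By generic flatness and Theorem \ref{thm-HY}, the same holds for $\tau(a^{1/m})+I_u$ at all closed points of a dense open subset of $\mathcal B'$. The induction hypothesis handles the complement.
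\end{proof}

\section{Frobenius liftings and the top Chern class}\label{sec-frobenius}

In this section $\mE$ is $g$-admissible for a map $g$ to a torus. Put $L=\det\mE$ and $d=c_n(\mE)$. By Lemma \ref{lem-finite}, $d\ge0$. We assume that
\begin{equation}\label{eq-contra}
\vol(L)>(n+1)^{n-1}d
\end{equation}
and derive a contradiction.

\subsection{Choice of constants and reduction modulo $p$}\label{subsec-constants}
Fix a very ample divisor $A$ such that $T_X(-\log D)\otimes A$ is globally generated. Fix an integer $c>2(n+1)$ such that $(c-n-1)A-K_X$ is ample. For $m\ge1$ put
\[
N=mL-cA,\qquad N'=N+K_X+(n+1)A,\qquad M=(n+1)m-1 .
\]
Then $mL-N'$ is ample. We fix $m$ so large that
\begin{equation}\label{eq-count}
(M+1)\frac{\vol(N)}{n!}>d\binom{M+n+2}{n+1}.
\end{equation}
This is possible by \eqref{eq-contra} and continuity of the volume. Indeed, after division by $m^{n+1}/n!$, the two sides tend to $(n+1)\vol(L)$ and $(n+1)^nd$.

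Spread out $X$, $D$, $\mE$, $A$, the units $g_j$ and the partition $U=\bigsqcup U_\beta$ over a smooth $\mathbb Z$-algebra $R\subset\mathbb C$. After localizing $R$, we may assume the following.
\begin{itemize}
\item The stated properties of $A$ and of the $U_\beta$ hold on all geometric fibres.
\item There is an open set $\mathcal U\subset\mathbb A^\kappa_R$, surjecting onto $\Spec R$, over which Lemma \ref{lem-finite} holds.
\item The hypotheses of Proposition \ref{prop-uniform} hold.
\item For a fixed $c'>0$, the divisor $c'A-N-(3n+2M)A$ is linearly equivalent to an effective divisor on all fibres.
\end{itemize}
By the last condition and Serre vanishing, there is an integer $\rho$ such that
\begin{equation}\label{eq-rho}
(M+1)\,h^0\big(j(N+(3n+2M)A)\big)\le\rho\,j^n
\end{equation}
on all fibres, for all $j$ above a fixed bound.

Now choose a map $R\to k=\overline{\mathbb F}_p$, where $p>\max(M,\rho,p_0)$. We take $p$ so large that \eqref{eq-rho} holds for $j=p$ and
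\begin{gather}
H^i(X_k,K_X+jA)=0\quad\text{for } i>0,\ j\ge p,\label{eq-serre}\\
(M+1)\,h^0(X_k,pN)>p^nd\binom{M+n+2}{n+1}.\label{eq-count-p}
\end{gather}
The second condition follows from \eqref{eq-count} and semicontinuity of $h^0$. For the rest of the section we work over $k$ and drop the subscript. Since $R$ is smooth over $\mathbb Z$, the data $X$, $D$ and $g_j$ lift to $W_2(k)$.

Choose $u\in\mathcal U(k)$ with $\det(u_j^{p^{i}})_{0\le i<\kappa,\,1\le j\le\kappa}\ne0$. This is a non-empty open condition. Put
\[
\omega=\sum_j u_j\,d\log g_j,\qquad \omega'=\sum_j u_j^p\,d\log g_j .
\]
Let $I$ be the ideal of the zero scheme of $\omega\in H^0(X,\mE)$. It has colength $d$.

\begin{lem}\label{lem-nontangent}
If $W\subset U$ is a subvariety of positive dimension, then the pullback of $\omega$ to $W_{\rm reg}$ is non-zero.
\end{lem}

\begin{proof}
Suppose that it vanishes. The Cartier operator fixes logarithmic differentials, so $\sum_ju_j^{1/p^i}d\log g_j=0$ on $W_{\rm reg}$ for all $i\ge0$. By the choice of $u$, every $dg_j$ then vanishes on $W_{\rm reg}$. But the generic point of $W$ lies in some $U_\beta$, so $g|_W$ is generically unramified. This is a contradiction.
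\end{proof}

\subsection{A vector bundle and a connection on $X\times\PP^1$}
We recall the construction of \cite{DI87}; see \cite[Section 10]{EV92} for the logarithmic case. Cover the lift of $X$ by affine charts, indexed by $\alpha$, with \'etale coordinates $x_1,\dots,x_n$ in which the lift of $D$ is a union of coordinate hyperplanes. Let $\phi_\alpha$ be the Frobenius lifting on a chart with $\phi_\alpha^*x_i=x_i^p$. The differences $(\phi_\alpha^*-\phi_{\alpha'}^*)/p$ define a cocycle
\[
h_{\alpha\alpha'}\colon F^*\Omega^1_X(\log D)\to\mO_X .
\]
Each $g_j$ is locally a unit times a Laurent monomial in the equations of $D$. Therefore $\phi_\alpha^*g_j=g_j^p(1+p\,\eta_{\alpha j})$ for a regular function $\eta_{\alpha j}$, and
\[
h_{\alpha\alpha'}(F^*d\log g_j)=\eta_{\alpha j}-\eta_{\alpha'j}.
\]
Put $\eta_\alpha=\sum_ju_j^p\eta_{\alpha j}$, so that $h_{\alpha\alpha'}(F^*\omega)=\eta_\alpha-\eta_{\alpha'}$.

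Away from $D$, write $\omega=\sum\omega_i\,dx_i$. The linear map $\phi_\alpha^*/p\colon F^*\Omega_X^1\to\Omega_X^1$ sends $F^*dx_i$ to $x_i^{p-1}dx_i$, and $F^*d\log g_j$ to $d\log g_j+d\eta_{\alpha j}$. Evaluating it on $F^*\omega$ in these two ways gives
\begin{equation}\label{eq-zeta}
\omega'+d\eta_\alpha=\sum_i\omega_i^p\,x_i^{p-1}dx_i .
\end{equation}

Glue the bundles $F^*\mE\oplus\mO_X$ on the charts by identifying $(\xi,f)$ on the chart $\alpha$ with $(\xi,f-h_{\alpha\alpha'}(\xi))$ on the chart $\alpha'$. This gives a vector bundle $V$ of rank $n+1$ with $\det V=L^p$. It has the global sections
\[
e_0=(0,1),\qquad e_1=(F^*\omega,\eta_\alpha).
\]
Let $\lambda$ be the affine coordinate on $\PP^1$, and set
\[
Y=X\times\PP^1,\qquad \mathcal W=V\boxtimes\mO(1),\qquad \mL=\det\mathcal W=L^p\boxtimes\mO(n+1).
\]
The section $\sigma=e_1+\lambda e_0$ of $\mathcal W$ has no zero at $\lambda=\infty$. If $f_1,\dots,f_n$ are the components of $\omega$ in a local frame of $\mE$, then the zero scheme of $\sigma$ has ideal
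\[
J=(f_1^p,\dots,f_n^p,\ \lambda+\eta_\alpha).
\]
It lies in $U\times\mathbb A^1$, has one point over each zero of $\omega$, and has length $p^nd$. As $J$ is locally generated by a regular sequence of length $n+1$,
\[
\operatorname{length}(\mO_Y/J^{M+2})=p^nd\binom{M+n+2}{n+1}.
\]
So \eqref{eq-count-p} provides a non-zero section
\begin{equation}\label{eq-s}
s\in H^0\big(Y,(N^p\boxtimes\mO(M))\otimes J^{M+2}\big).
\end{equation}
We regard $s$ as a section on $X$ of the bundle $\mathcal P=N^p\otimes k[\lambda]_{\le M}$. After multiplying by a power of $\lambda$, we may assume that its degree in $\lambda$ is exactly $M$.

The line bundle $N^p$ has a canonical connection, for which $p$-th powers of frames are horizontal. We always use such frames. Define a logarithmic connection on $\mathcal P$ by
\[
\nabla_v=v+\omega'(v)\,\partial_\lambda,\qquad v\in T_X(-\log D).
\]
In any \'etale coordinates on $U$, write $\partial_i=\partial/\partial x_i$ and $\nabla_i=\nabla_{\partial_i}$. The $\nabla_i$ are derivations of $\mO_X[\lambda]$, and they commute because $\omega'$ is closed.

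\begin{lem}\label{lem-connection}
The derivations $\nabla_v$ preserve $J$. In \'etale coordinates on $U$,
\begin{equation}\label{eq-pcurv}
\nabla_i^p=-\,\omega(\partial_i)^p\,\partial_\lambda .
\end{equation}
\end{lem}

\begin{proof}
For the first claim, work near a zero of $\omega$ in the coordinates of a chart $\alpha$. We have $\nabla_i(f_j^p)=0$. By \eqref{eq-zeta}, $\nabla_i(\lambda+\eta_\alpha)=\omega_i^px_i^{p-1}$. This lies in $J$, because $\omega_i\in I$.

For the second claim, the derivation $\nabla_i^p$ kills $\mO_X$ and sends $\lambda$ to $\partial_i^{p-1}(\omega'(\partial_i))$. Now apply the standard identity $\partial_i^{p-1}(\partial_ig/g)=-(\partial_ig/g)^p$ to each $g_j$.
\end{proof}

\subsection{The module generated by the derivatives}
Let $\mS_0=\mO_X\cdot s\subset\mathcal P$. Let $\mS_{j+1}$ be the $\mO_X$-submodule generated by $\mS_j$ and all $\nabla_v\mS_j$. Put
\[
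\mS=\mS_{(n+1)p},\qquad \mS_\infty=\bigcup\nolimits_j\mS_j|_U .
\]
In coordinates on $U$, the module $\mS_j$ is generated by the $\nabla^\gamma s$ for multi-indices $\gamma$ with $|\gamma|\le j$.

\begin{lem}\label{lem-gg}
The sheaf $\mS_j\otimes A^{2j}$ is globally generated for every $j$.
\end{lem}

\begin{proof}
The case $j=0$ is clear. Take global sections $t$ of $\mS_j\otimes A^{2j}$, $v$ of $T_X(-\log D)\otimes A$, and $y\neq0$ of $A$. The expression $y^{2j+1}\nabla_v(t/y^{2j})$ is independent of frames. Locally it equals $y\nabla_vt-2j\,v(y)\,t$, so it is a global section of $\mS_{j+1}\otimes A^{2j+2}$. By induction, these sections and the $y^2t$ generate that sheaf where $y\ne0$.
\end{proof}

\begin{lem}\label{lem-generators}
At every point of $U$, the module $\mS_\infty$ is generated by at most $\rho$ elements.
\end{lem}

\begin{proof}
It suffices to treat a closed point. Let $\mathfrak m=(x_1,\dots,x_n)$ be its ideal. Consider the module $Q=\mS_\infty/\mathfrak m^{[p]}\mS_\infty$ over $k[x_1,\dots,x_n]/(x_1^p,\dots,x_n^p)$. The operators $\nabla_i$ act on it.

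We claim that $Q$ is free. Choose minimal generators, and suppose that there is a non-trivial relation among them. Take one for which the least $\mathfrak m$-adic order of a coefficient is as small as possible. This order is positive. Applying a suitable $\nabla_i$ gives a non-trivial relation of smaller order, because all exponents are less than $p$. This proves the claim. Thus the minimal number of generators is $p^{-n}\dim_kQ$.

Since $\partial_\lambda^{M+1}=0$ on $\mathcal P$, formula \eqref{eq-pcurv} shows that $\mS_\infty=\mS_{(n+M)p}|_U$. The global sections of $A^{np}$ span $\mO_X/\mathfrak m^{[p]}$. So, by Lemma \ref{lem-gg}, $Q$ is spanned over $k$ by global sections of a subsheaf of $\mathcal P\otimes A^{(3n+2M)p}$. By \eqref{eq-rho}, $\dim_kQ\le\rho\,p^n$.
\end{proof}

A priori, generating $\mS_\infty$ takes derivatives of order about $Mp$. The next proposition shows that order $(n+1)p$ is enough outside a finite set. This is why the constant $c$ could be chosen before $m$.

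\begin{prop}\label{prop-invariance}
There is a finite set $\Sigma\subset U$ such that $\partial_\lambda\mS\subset\mS$ on $U\setminus\Sigma$.
\end{prop}

\begin{proof}
By Lemma \ref{lem-nontangent}, $\omega$ has finitely many zeros as a section of $\Omega^1_U$. Away from them, $\mS_\infty$ is stable under $\partial_\lambda$ by \eqref{eq-pcurv}. It remains to show that $\mS=\mS_\infty$ at the generic point of every subvariety $W\subset U$ of dimension $w>0$.

Near a general point of $W$, choose \'etale coordinates with
\[
W=\{x_{w+1}=\dots=x_n=0\}.
\]
By Lemma \ref{lem-nontangent}, we may order $x_1,\dots,x_w$ so that $\omega(\partial_1)$ is invertible at the generic point of $W$. Put $\Phi=\mS_\infty\otimes k(W)$. It has dimension at most $\rho$ by Lemma \ref{lem-generators}. The operator $\partial_\lambda$ acts linearly on $\Phi$. The operator $\nabla_1$ also acts on $\Phi$, because $\partial_1$ is tangent to $W$.

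Let $\Phi_0$ be the span of the images of the $\nabla^\gamma s$ with all $\gamma_i<p$. Define
\[
\Phi_{j+1}=\Phi_j+\nabla_1\Phi_j .
\]
By the Leibniz rule these are $k(W)$-subspaces, and $\Phi_j$ lies in the image of $\mS_{n(p-1)+j}$. For dimension reasons, $\Phi_\rho$ is stable under $\nabla_1$. It is then stable under $\nabla_1^p$, and hence under $\partial_\lambda$ by \eqref{eq-pcurv}.

Again by \eqref{eq-pcurv}, the space $\Phi$ is spanned by the images of the $\partial_\lambda^j\nabla^\gamma s$ with $j\ge0$ and all $\gamma_i<p$. Therefore $\Phi_\rho=\Phi$. As $\rho<p$, the module $\mS$ surjects onto $\Phi$, and Nakayama's lemma finishes the proof.
\end{proof}

\begin{lem}\label{lem-leading}
There is a non-zero $a\in H^0(X,N')$ with the following property. Near each point of $U$, the module $\mS$ has a section which, in local frames, has the form
\[
a^p\lambda^M+(\text{terms of lower degree in }\lambda).
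\]
\end{lem}

\begin{proof}
Let $b\in H^0(X,N^p)$ be the coefficient of $\lambda^M$ in $s$. Locally write $b=\sum_{\gamma_i<p}b_\gamma^p\,x^\gamma$. The $b_\gamma$ generate the non-zero ideal $\mathfrak a=(b)^{[1/p]}$. Multiplication by $b$, followed by the Cartier trace $F_*\omega_X\to\omega_X$, gives a surjection
\[
F_*\omega_X\otimes A^{n+1}\to\mathfrak a\otimes N'.
\]
The source is $0$-regular with respect to $A$ by \eqref{eq-serre}, so it is globally generated. Hence $\mathfrak a\otimes N'$ has a non-zero global section $a$.

The coefficient of $\lambda^M$ in $\nabla^\gamma s$ is $\partial^\gamma b$. By descending induction on $\gamma$, the functions $\partial^\gamma b$ with all $\gamma_i<p$ generate the ideal $(b_\gamma^p)_\gamma=\mathfrak a^{[p]}$. This ideal contains $a^p$, and the corresponding $\nabla^\gamma s$ lie in $\mS$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-subsheaf}}

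\begin{proof}[Proof of Theorem \ref{thm-subsheaf}]
By Lemma \ref{lem-torus}, it suffices to contradict \eqref{eq-contra}. We keep the notation above.

\medskip\noindent\emph{Step 1. The base ideal.}
Let $\mathfrak b\subset\mO_Y$ be the ideal generated by the local sections of $\mS$, viewed as sections of $N^p\boxtimes\mO(M)$. By \eqref{eq-s} and Lemma \ref{lem-connection}, we have $\mathfrak b\subset J^{M+2}$. By Lemma \ref{lem-gg}, the sheaf $\mathfrak b\otimes\mathcal M$ is globally generated, where
\[
\mathcal M=(N\otimes A^{2(n+1)})^p\boxtimes\mO(M).
\]
The line bundle $\mL^m\otimes\mathcal M^{-1}=A^{(c-2n-2)p}\boxtimes\mO(1)$ is ample. So, on the blow-up $\pi\colon Y'\to Y$ of $\mathfrak b$, the line bundle $\pi^*\mL^m\otimes\mathfrak b\mO_{Y'}$ is ample. For large $l$ we have $R\pi_*(\mathfrak b^l\mO_{Y'})=\mathfrak b^l$. Serre vanishing on $Y'$ therefore gives
\begin{equation}\label{eq-H1}
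H^1(Y,\omega_Y\otimes\mL^{ml+1}\otimes\mathfrak b^l)=0\quad\text{for all large }l .
\end{equation}

\medskip\noindent\emph{Step 2. Choice of a zero and of $q$.}
Apply Proposition \ref{prop-uniform} to the section $a$ of Lemma \ref{lem-leading}, and let $x$ be the resulting zero of $\omega$. As $p>M\ge m$, there are arbitrarily large powers $q$ of $p$ of the form $q=ml+1$. Choose one for which \eqref{eq-H1} holds and $a^{\lceil q/m\rceil}\notin I_x^{[q]}$. Then $a^l\notin I_x^{[q]}$. Frobenius is faithfully flat on $\mO_{X,x}$, so $a^{pl}\notin I_x^{[pq]}$. By (R1), there is $h\in\mO_{X,x}$ with
\begin{equation}\label{eq-nonzero}
\Res_x\big[h\,a^{pl}\,dx\,/\,f_1^{pq},\dots,f_n^{pq}\big]\ne0,
\end{equation}
where $dx=dx_1\wedge\dots\wedge dx_n$. Moreover, $J$ has $n+1$ local generators and $(M+2)l>(n+1)(q-1)$. Hence
\begin{equation}\label{eq-contain}
\mathfrak b^l\subset J^{(M+2)l}\subset J^{[q]} .
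\end{equation}

\medskip\noindent\emph{Step 3. A section along $\{x\}\times\PP^1$.}
Let $X_0\subset U$ be a small neighbourhood of $x$ on which $h$ and all our frames are defined, and which contains no other point of $\Sigma$. Let $s'$ be the section of $\mS$ on $X_0$ given by Lemma \ref{lem-leading}, and put
\[
s''=\frac{m!}{M!}\,\partial_\lambda^{M-m}s'=a^p\lambda^m+(\text{terms of lower degree in }\lambda).
\]
By Proposition \ref{prop-invariance}, $s''$ is a section of $\mS$ on $X_0\setminus\{x\}$.

In our frames, sections of $\omega_Y\otimes\mL^q$ on $X_0\times\PP^1$ are polynomials in $\lambda$ of degree at most $(n+1)q-2$, multiplied by $dx\wedge d\lambda$. Since $Ml\le(n+1)q-2$, the expression
\[
t_0=h\,(s'')^l\,dx\wedge d\lambda
\]
is such a section. It is the product of $(s'')^l$, viewed as a section of $\mO(Ml)$, with a regular section. Thus $t_0$ vanishes along $\mathfrak b^l$ on all of $(X_0\setminus\{x\})\times\PP^1$, including $\lambda=\infty$.

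Consequently $t_0$ on $X_0\times\PP^1$ and $0$ on $(X\setminus\{x\})\times\PP^1$ glue to a global section of $\omega_Y\otimes\mL^q\otimes\mO_Y/\mathfrak b^l$. By \eqref{eq-H1}, it lifts to some $t\in H^0(Y,\omega_Y\otimes\mL^q)$.

\medskip\noindent\emph{Step 4. The residues.}
Write $q=p^e$. We apply Theorem \ref{thm-residue} to $t$ and to the section $F^{e*}\sigma$ of $F^{e*}\mathcal W$. This bundle has determinant $\mL^q$, and the zero scheme has ideal $J^{[q]}$.

By \eqref{eq-contain}, the residue of $t$ vanishes at every zero that does not lie over $x$. At the unique zero $y$ over $x$, it equals
\[
\Res_y\big[t_0\,/\,f_1^{pq},\dots,f_n^{pq},(\lambda+\eta_\alpha)^q\big].
\]
Use $\mu=\lambda+\eta_\alpha$ as the fibre coordinate. Then $dx\wedge d\lambda=dx\wedge d\mu$. Since $ml=q-1$,
\[
(s'')^l=a^{pl}\mu^{q-1}+(\text{terms of lower degree in }\mu).
\]
By (R2), the residue at $y$ is the non-zero number \eqref{eq-nonzero}. So the sum of the residues is non-zero, contradicting Theorem \ref{thm-residue}.
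\end{proof}

\section{Bogomolov--Miyaoka--Yau inequality}\label{sec-BMY}

\subsection{Proof of Theorem \ref{thm-main}}

\begin{proof}[Proof of Theorem \ref{thm-main}]
(1) Let $\mathcal X$ be the smooth Deligne--Mumford stack given by the standard orbifold structure of $X$. Its generic stabilizer is trivial, so it is a quotient stack \cite{EHKV01}. By \cite[Theorem 1]{KV04}, a smooth separated Deligne--Mumford quotient stack with quasi-projective coarse space has a finite flat cover by a smooth quasi-projective scheme. We thus obtain a finite flat surjection $\pi\colon X'\to\mathcal X$ from a smooth projective variety.

The sheaf $\mE=\pi^*\Omega^1_{\mathcal X}$ is locally free of rank $n$. It is a subsheaf of $\Omega^1_{X'}$, because $\pi$ is generically \'etale. The composite $g$ from $X'$ to the abelian variety is finite and factors through $\mathcal X$. So $\mE$ is $g$-admissible, with $D=0$ and $U=X'$.

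The variety $X$ is klt and contains no rational curve, so $K_X$ is nef by the cone theorem. Therefore
\[
\vol(\det\mE)=\deg\pi\cdot K_X^n,\qquad c_n(\mE)=\deg\pi\cdot(-1)^n\,\widehat c_n(X),
\]
and Theorem \ref{thm-subsheaf} gives the result.

(2) Let $g\colon U\to G$ be finite. We claim that along each component $D_i$ of $D$, some element of $\Lambda_g$ has non-zero residue. The map to the abelian quotient of $G$ extends to $X$. Trivialize $G$ over a neighbourhood of the image of the generic point of $D_i$. If all residues vanished, the torus coordinates of $g$ would have order zero along $D_i$, and $g$ would extend to its generic point. This contradicts the valuative criterion of properness for $g$.

So $\mE=\Omega^1_X(\log D)$ is $g$-admissible. It has $\det\mE=K_X+D$, and $c_n(\mE)=(-1)^ne(U)$ by the logarithmic Gauss--Bonnet formula. Now apply Theorem \ref{thm-subsheaf}.
\end{proof}

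\subsection{Proof of Theorem \ref{thm-singular}}

\begin{proof}[Proof of Theorem \ref{thm-singular}]
Choose an snc pair $(X,D)$ with $X\setminus D=Z_{\rm reg}$ on which the map to $\operatorname{Gr}(n,\operatorname{Lie}G)$ extends to a morphism. Let $\mE$ be the pullback of the tautological rank $n$ quotient of $(\operatorname{Lie}G)^\vee$. Both $\mE$ and the image of
\[
(\operatorname{Lie}G)^\vee\otimes\mO_X\to\Omega^1_X(\log D)
\]
are torsion-free quotients of the same trivial bundle. They agree on $Z_{\rm reg}$, so they coincide. Hence $\mE$ is admissible, with $U=Z_{\rm reg}$ and condition (a) at every point.

As $\mE$ is generated by the invariant forms and $\dim D<n$, a general invariant form has reduced zero scheme disjoint from $D$. The same holds for the intersection of $n$ general Pl\"ucker hyperplanes. Thus $c_n(\mE)=\operatorname{crit}(Z)$ and $\vol(\det\mE)=c_1(\mE)^n=\operatorname{pl}(Z)$. Theorem \ref{thm-subsheaf} completes the proof.
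\end{proof}

\subsection{Optimality}\label{subsec-examples}
We end by showing that neither the constant nor the finiteness assumption can be improved.

\begin{ex}\label{ex-ball}
For every $n$ there is a torsion-free cocompact arithmetic lattice $\Gamma\subset\mathrm{PU}(n,1)$ with positive first Betti number \cite{Kaz77}. So the ball carries a non-zero $\Gamma$-invariant holomorphic one-form. We recall the standard argument that its translates generate the cotangent bundle of a finite cover.

The commensurator of $\Gamma$ is dense in $\mathrm{PU}(n,1)$, which acts transitively on unit tangent vectors. Hence the translates of the form by the commensurator span the cotangent space at each point. Finitely many of them do so on a compact fundamental domain. They are invariant under a normal subgroup $\Gamma'\subset\Gamma$ of finite index, and so are their $\Gamma$-translates.

The quotient $X$ of the ball by $\Gamma'$ therefore has globally generated cotangent bundle and finite Albanese map. Hirzebruch proportionality gives
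\[
K_X^n=(n+1)^{n-1}(-1)^ne(X)>0 .
\]
So equality occurs in both parts of Theorem \ref{thm-main}. Applying the construction of Lemma \ref{lem-torus} to $X$ gives smooth affine varieties, finite over tori, for which the ratio of the two sides tends to $1$. Thus the constant in Theorem \ref{thm-main} (2) is optimal also for tori.
\end{ex}

\begin{ex}
Let $X$ be as in Example \ref{ex-ball}, with $n\ge3$. If $n$ is odd, blow up a point. This raises $e$ by $n-1$. If $n$ is even, blow up a smooth curve $C$. This changes $e$ by $(n-2)e(C)<0$. In both cases $(-1)^ne$ decreases and the volume is unchanged. The resulting manifold has big canonical divisor and generically finite Albanese map, and it violates the inequality $\vol(K)\le(n+1)^{n-1}(-1)^ne$.
\end{ex}

\end{document}
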